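\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\LL}{\mathsf L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\title{Condensation without superfluidity\\ in punctured domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Bose gas is condensed if one orbital is macroscopically occupied, and superfluid if its energy responds to a twist of the boundary conditions. We prove that the first property does not imply the second for an interacting gas in three dimensions in the thermodynamic limit. The pair potential is bounded, repulsive and of finite range, and the coupling is small but fixed. The gas moves in a connected domain, obtained from a large torus by removing walls of zero volume. In the ground state a positive fraction of the particles occupies the constant orbital, and yet the superfluid density is zero in every direction. We also treat random punctures. If unit cubes are removed independently, then at every positive chemical potential the weakly coupled gas is both condensed and superfluid throughout the percolating phase. Below the percolation threshold it is neither. Both results come from an exact decomposition of the ground state path measure, which exhibits independent particles on the edges of a network inside the domain. We end with some open problems.
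\end{abstract}

\section{Introduction}

The simplest Bose gas consists of $N$ free particles on the torus $\Omega=\R^3/L\Z^3$. In its ground state all particles occupy the constant orbital, and a twist of the boundary conditions by a phase $|\phi|\le\pi$ raises the energy by $N\phi^2/2L^2$. The first property is Bose--Einstein condensation and the second is superfluidity. Both are expressions of the Poincar\'e inequality on $\Omega$, without and with a vector potential.

Lieb, Seiringer and Yngvason \cite{LSYp} extended these inequalities to domains from which a small set has been removed. Their purpose was to prove the two properties for an interacting gas in the Gross--Pitaevskii limit \cite{LS,LSYs}, where the punctures are neighborhoods of the other particles. In that limit the interaction is scaled down as $N$ grows. Condensation in the thermodynamic limit, with a fixed interaction, was proved only recently, for the homogeneous dilute hard-sphere gas \cite{OAI}.

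The two properties appear together in \cite{LSYs}, and the relation between them is singled out there as an unresolved issue. Superfluidity does not imply condensation, as the one-dimensional hard-core gas shows \cite{Len,LSYs}. The question is whether condensation implies superfluidity. An ideal gas among random obstacles condenses into a single cavity \cite{KL}, but such a condensate is localized and cannot survive a fixed repulsion. For interacting particles, simulations indicate that disorder can push the superfluid fraction below the condensate fraction \cite{ABCG}, and phases with long-range order but no stiffness in one direction have been predicted for layered disorder \cite{MGNTV,PRD}. The closest rigorous result is that of K\"onenberg, Moser, Seiringer and Yngvason \cite{KMSY}. It gives complete condensation with an arbitrarily small superfluid fraction, in one dimension and in a mean-field scaling.

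We answer the question in the negative, in three dimensions and in the thermodynamic limit. Let $\Gamma\subset\Omega$ be closed and let $\Lambda=\Omega\setminus\Gamma$. For a bounded vector field $A$ consider
\begin{equation}\label{ham}
H_N(A)=\sum_{j=1}^N\tfrac12\big(-i\nabla_j+A(x_j)\big)^2+\eps\sum_{i<j}v(x_i-x_j)
\end{equation}
on symmetric functions in $L^2(\Lambda^N)$, with Dirichlet conditions on $\Gamma$. The potential $v$ is even, bounded, nonnegative, compactly supported, and bounded below by a positive constant near the origin. Let $E_N(A)$ be the lowest eigenvalue of (\ref{ham}).

We fix a chemical potential $\mu>0$ and let $N$ be any minimizer of $E_N(0)-\mu N$. Let $\Psi$ be any nonnegative normalized ground state of $H_N(0)$. (The ground state is unique if $\Lambda$ is connected.) The number of particles in the constant orbital is
\[
N_0=\frac1{L^3}\iint\gamma(x,y)\,dx\,dy,\qquad
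\gamma(x,y)=N\int\Psi(x,X)\Psi(y,X)\,dX .
\]
Following \cite{LSYs}, we define the superfluid fraction in the direction $e_1$ by
\begin{equation}\label{fs}
f_s(\phi)=\frac{2L^2}{N\phi^2}\big(E_N(\phi e_1/L)-E_N(0)\big),\qquad 0<|\phi|\le\pi ,
\end{equation}
and similarly in the other directions. It lies between $0$ and $1$. Throughout, $v$, $\mu$ and $\eps$ are held fixed as $L\to\infty$.

The domain in our main theorem is built from nested rooms. Starting from a large number $\ell_0$, put
\[
r_j=\ell_j^{3/4},\qquad \ell_{j+1}=2\ell_j+3r_j .
\]
A \emph{room of level $j$} is a cube of side $\ell_j$. Its \emph{door} is the open square of side $r_j$ in the middle of the face with outward normal $e_1$, and its \emph{wall} is the rest of its boundary. A room of level $j+1$ contains eight rooms of level $j$, whose centers are displaced from its own by $\frac12(\ell_j+r_j)(\pm1,\pm1,\pm1)$. They are thus separated from each other, and from its wall, by gaps of width $r_j$. Let $\Gamma_J$ be the union of the walls of one room of level $J$ and of all the rooms inside it. We place it in the torus of side $L=\ell_J+r_J$. The set $\Gamma_J$ has zero volume and its complement is connected.

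\begin{theorem}[Condensation without superfluidity]\label{T1}
Given $v$ and $\mu>0$, let $\ell_0$ be large enough. There are positive constants $\eps_0$, $c$ and $C$ such that the following holds for $0<\eps\le\eps_0$, for $\Gamma=\Gamma_J$ and for all large $J$. The particle number satisfies $cL^3\le\eps N\le CL^3$, and
\begin{equation}\label{bec}
N_0\ge cN .
\end{equation}
On the other hand, if $1\le R\le L$ and $A$ is a Lipschitz vector field with $|A|+R|\nabla A|\le\alpha$, then
\begin{equation}\label{nosf}
0\le E_N(A)-E_N(0)\le C R^{-2/9}N\alpha^2 .
\end{equation}
In particular, the superfluid fraction is at most $CL^{-2/9}$ in every direction.
\end{theorem}

\noindent{\it Remarks.} 1. The case $R\ll L$ of (\ref{nosf}) is important. A single wall across the torus would make (\ref{fs}) vanish without changing the gas in the bulk. Here the response to \emph{every} slowly varying vector potential vanishes, uniformly in $L$. The superfluid density is therefore zero also when it is defined by the transverse response at long wavelengths \cite{HM}, with the limit $L\to\infty$ taken first.

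\smallskip
2. The condensate is extended, since the orbital in (\ref{bec}) is the constant function. The medium is homogeneous on large scales, in the sense that the rooms of each level have a limiting density. The rooms of level $0$ fill all but a fraction $C\ell_0^{-1/4}$ of the volume.

\smallskip
3. The mechanism is that condensation requires a bounded resistance between distant points, whereas superfluidity requires a positive conductivity. A passage leading out of a room of level $j$ has length of order $\ell_j$ and cross section $r_j^2$, so the resistances $\ell_j^{-1/2}$ are summable. But the part of the volume that lies outside the rooms of level $j$ tends to zero with $j$, and the rooms themselves are dead ends. Rooms and passages are also the classical counterexamples to the Poincar\'e inequality \cite{Maz}.

\medskip
For independent random punctures the two properties do not separate. Let $L$ be an integer and divide $\Omega$ into closed unit cubes. Each cube is \emph{vacant} with probability $p$ and \emph{occupied} otherwise, independently of the others. Let $p_c$ be the threshold for site percolation on $\Z^3$.

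\begin{theorem}[Random punctures]\label{T2}
Let $p>p_c$ and $\mu>0$. There are positive constants $\eps_0$ and $c$ such that the following holds for $0<\eps\le\eps_0$ and $0<|\phi|\le\pi$. With probability tending to one as $L\to\infty$,
\[
N_0\ge cN\qquad\text{and}\qquad f_s(\phi)\ge c
\]
for every closed set $\Gamma$ contained in the union of the occupied cubes.
\end{theorem}

\noindent{\it Remarks.} 1. The threshold is sharp. If $p<p_c$ and $\Gamma$ is the union of the occupied cubes, then with probability tending to one all components of $\Lambda$ have diameter $O(\log L)$ \cite{Gri}. A twist is then a gauge transformation, so $f_s=0$. The ground states with a definite particle number in each component span the ground space. For them Lemma~\ref{L1} below bounds every eigenvalue of $\gamma$ by $C\eps^{-1}(\log L)^3$.

\smallskip
2. As in \cite{LSYp}, the constants do not depend on the shape of $\Gamma$. The theorem therefore covers the Kac--Luttinger model \cite{KL}, in which $\Gamma$ is a union of unit balls centered at Poisson points, provided the intensity is below an absolute constant. Indeed, the cubes that meet a ball are then dominated by independently occupied cubes with $p>p_c$ \cite{LSS}. For this model condensation was known for interactions that are scaled down as $N$ grows \cite{BKP,BKPS}.

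\smallskip
3. The chemical potential may be arbitrarily small. The particles then sit in rare large cavities, and coherence is maintained by tunneling through the narrow channels between them.

\medskip
The proofs use the Feynman--Kac representation on a short time interval. From \cite{OAI} we take the idea of moving a particle over a long distance by shifting the midpoints of many paths along a random route, the second moment estimate for the average over routes, and the detours around bad regions. Averaging over unpredictable routes goes back to \cite{BPP,HaM} and was applied to ordering problems in \cite{AMMSS,GS}.

The new ingredient is Proposition~\ref{P1}. After a suitable conditioning, obtained by a bond decomposition of Edwards--Sokal type \cite{ES}, a fixed fraction of the particles becomes \emph{exactly} independent. Each of them chooses at random between two neighboring cavities. This reduces condensation to the geometry of a network of cavities inside $\Lambda$, whatever the rest of $\Lambda$ looks like. It also allows the effects of many disjoint cycles to be multiplied, which gives the lower bound on $f_s$. No result of \cite{OAI} is used.

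Proposition~\ref{P1} is proved in Section~\ref{S2}, and routes are studied in Section~\ref{S3}. The theorems are proved in Section~\ref{S4}. Section~\ref{S5} lists open problems, and the appendix constructs the random curves that guide the routes.

\section{Reduction to independent particles}\label{S2}

From now on $\eps$ is small and $L$ is large. The letters $c$ and $C$ denote positive constants that do not depend on $L$, $\eps$ or $\Gamma$. We write $\nu(f)=\sum_jf(x_j)$ and $\HH=\bigoplus_n(H_n(0)-\mu n)$. The lowest eigenvalue of $\HH$ is $E=E_N(0)-\mu N$. Recall that, without a vector potential, dropping the symmetry requirement does not lower the ground state energy.

\begin{lemma}[Local density]\label{L1}
There are constants $D\ge1$, $c_1>0$ and $C$, depending only on $v$ and $\mu$, with the following property. Let $|f|\le\mu/2$, and let $\varrho_f$ be the density of a ground state of $\HH+\nu(f)$ with a definite particle number. Then
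\[
\int_{B(x,1)}\varrho_f\le\frac C\eps\quad\text{for all }x,\qquad
\int_{B(x,D)}\varrho_f\ge\frac{c_1}\eps\quad\text{if }B(x,D)\subset\Lambda .
\]
\end{lemma}

\begin{proof}
Let $\Psi_f$ be the ground state, $E_f$ its energy, and $\chi$ a real Lipschitz function. The expectation of $\HH+\nu(f)-E_f$ in $\chi(x_j)\Psi_f$ equals $\frac12\langle|\nabla\chi(x_j)|^2\rangle$. The particles other than the $j$th have energy at least $E_f$, so this operator is bounded below by $\eps\sum_{i\ne j}v(x_i-x_j)-\frac32\mu$. Summing over $j$ gives
\[
\eps\Big\langle\sum_{i\ne j}\chi(x_j)^2v(x_i-x_j)\Big\rangle\le\int\big(\tfrac32\mu\chi^2+\tfrac12|\nabla\chi|^2\big)\varrho_f .
\]
Choose $s$ such that $v\ge c$ on $B(0,2s)$, and let $x$ maximize $\bar n=\int_{B(x,s)}\varrho_f$. Take $\chi=1$ on $B(x,s)$ and $\chi=0$ outside $B(x,2s)$. By Jensen's inequality $c\eps(\bar n^2-\bar n)\le C\bar n$, which proves the upper bound.

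For the lower bound, choose $D$ so large that $D/2$ exceeds the range of $v$ and that $B(x,D/2)$ supports a smooth normalized $\varphi$ with $\|\nabla\varphi\|_2^2\le\mu/2$. Adding a particle in the state $\varphi$ cannot lower the energy. Hence
\[
0\le\frac\mu4-\frac\mu2+\eps\|v\|_1\|\varphi\|_\infty^2\int_{B(x,D)}\varrho_f .\qedhere
\]
\end{proof}

Using $\Psi_f$ as a trial state for $\HH$, we also obtain the operator inequality
\begin{equation}\label{op}
\HH+\nu(f)\ge E+\int f\varrho_f .
\end{equation}

We now introduce the path measure. Let $A=\phi e_1/L$, where $\phi=0$ is allowed. Let $\Psi_A$ be a normalized ground state of $H_N(A)$, with $\Psi_0=\Psi$, and put
\[
\Phi=|\Psi_A|,\qquad \Delta=E_N(A)-E_N(0)\ge0 .
\]
Let $W$ be the Wiener measure on paths $[-\tau,\tau]\to\Omega$, with Lebesgue measure for the initial point, restricted to paths that stay in $\Lambda$. Diameters and displacements of paths always refer to lifts to $\R^3$. On $N$-tuples of paths define
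\[
\PP(d\omega)=e^{2\tau E_N(0)}\,\Phi(\omega(-\tau))\,\Phi(\omega(\tau))\,
e^{-\eps\sum_{i<j}\int v(\omega_i(t)-\omega_j(t))dt}\prod_jW(d\omega_j).
\]
Integrals with respect to $\PP$ are written $\PP[\,\cdot\,]$. The total mass is at most one. If $\phi=0$, then $\PP$ is a probability measure and the \emph{midpoints} $z_j=\omega_j(0)$ have the law $\Psi^2$. By (\ref{op}) and the Feynman--Kac formula,
\begin{equation}\label{fk}
\PP\Big[\exp\Big(-\sum_j\int_{-\tau}^\tau f(\omega_j(t))\,dt\Big)\Big]\le\exp\Big(-2\tau\int f\varrho_f\Big),\qquad |f|\le\mu/2 .
\end{equation}

Divide $\Omega$ into $\LL^3$ cubic cells of side $M=L/\LL$, indexed by the \emph{sites} of $(\Z/\LL\Z)^3$. We assume $M_0\le M\le2M_0$ for a fixed $M_0$, and we fix a further constant $\ell$. A \emph{network} in $\Lambda$ is a set of sites, called \emph{open}, together with the following data.
\begin{itemize}
\item The cell of each open site $a$ contains a \emph{cavity} $B(x_a,3D)\subset\Lambda$. We put $B_a=B(x_a,2D)$ and write $|B|$ for its volume.
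\item For each edge $\{a,b\}$ between neighboring open sites there is a \emph{channel}. This is a polygonal line from $x_a$ to $x_b$, with at most $\ell$ segments and length at most $\ell$, whose $\frac14$-neighborhood lies in $\Lambda$.
\end{itemize}

\begin{proposition}[Decoupling]\label{P1}
There are constants $\tau,c,C>0$ and a function $\delta=\delta(\eps)$, tending to zero with $\eps$, all depending only on $v,\mu,M_0,\ell$, such that the following holds for every network, with $m=\lfloor c/\eps\rfloor$. On an extension of the path space there are a $\sigma$-field $\GG$ and a $\GG$-measurable set of \emph{deficient} open sites with these properties.
\begin{itemize}
\item[\rm(a)] For every set $S$ of open sites, $\PP(\text{all sites of $S$ are deficient})\le e^{C\Delta}\delta^{|S|}$.
\item[\rm(b)] Call a site \emph{good} if it is open and not deficient. Each edge between good sites carries $m$ \emph{free} labels, and different edges carry different labels. This assignment, the endpoints of all paths, and the paths of the remaining labels are $\GG$-measurable.
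\item[\rm(c)] Given $\GG$, the midpoints of the free labels are independent, and those on the edge $\{a,b\}$ are uniformly distributed in $B_a\c\cup B_b$. The path of a free label is determined by $\GG$ and its midpoint, and has diameter at most $C$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $R_1=\ell+5D+R_0$, where $R_0$ is the range of $v$. Say that a path is \emph{at home} at the open site $a$ if it meets $B(x_a,D)$ and has diameter at most $1/16$. Let $Y_a$ be the time average of the number of particles in $B(x_a,4R_1)$.

\medskip
\emph{Step 1: Few sites have too few or too many particles.} We claim that for suitable $\tau$ and $C_1$, and every set $S$ of open sites,
\begin{align}
\PP(\text{each $a\in S$ has fewer than $c_1/4\eps$ paths at home})&\le2e^{C\Delta-c|S|/\eps},\label{few}\\
\PP(Y_a>C_1/\eps\text{ for each $a\in S$})&\le e^{-c|S|/\eps}.\label{many}
\end{align}
For (\ref{many}), apply (\ref{fk}) to a small negative multiple of $\sum_{a\in S}\one_{B(x_a,4R_1)}$, and use Lemma~\ref{L1} and Markov's inequality.

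For (\ref{few}), let $V=\bigcup_{a\in S}B(x_a,D)$. Let $Y$ be the time average of the number of particles in $V$, and let $X$ be the number of paths that meet $V$ and have diameter greater than $1/16$. On the event in (\ref{few}) we have $Y\le c_1|S|/4\eps+X$. Hence $Y\le c_1|S|/2\eps$ or $X\ge c_1|S|/4\eps$. By (\ref{fk}) with $f=\frac\mu2\one_V$ and Lemma~\ref{L1}, the first alternative has measure at most $\exp(-\tau\mu c_1|S|/2\eps)$.

To treat $X$, put $f_S(x)=\sum_{a\in S}e^{-|x-x_a|}$, so that $|\nabla f_S|\le f_S\le C$. By (\ref{op}) and Lemma~\ref{L1},
\[
\HH-E\ge\lambda_0\,\nu(f_S)-C|S|/\eps
\]
for some $\lambda_0>0$. Let $\Phi_\lambda=e^{\lambda\nu(f_S)/2}\Phi$. The eigenvalue equation for $\Psi_A$ and the diamagnetic inequality give
\[
\langle\Phi_\lambda,(\HH-E)\Phi_\lambda\rangle\le\Delta\|\Phi_\lambda\|^2+\frac{\lambda^2}8\langle\Phi_\lambda,\nu(|\nabla f_S|^2)\Phi_\lambda\rangle .
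\]
For small $\lambda\geq0$ these two bounds show that $\frac d{d\lambda}\log\|\Phi_\lambda\|^2\le C(|S|/\eps+\Delta)$. Therefore
\begin{equation}\label{herbst}
\langle\Phi,e^{\lambda\nu(f_S)}\Phi\rangle\le\exp\big(C\lambda(|S|/\eps+\Delta)\big),
\end{equation}
with $C$ and the admissible range of $\lambda$ independent of $\tau$.

Write $e^X=\prod_j(1+G(\omega_j))$, where $G$ is $e-1$ times the indicator function of the paths counted by $X$. Let $\bar G(x)$ be the mean of $G$ for Brownian motion started at $x$. In $\PP[G(\omega_1)\cdots G(\omega_k)]$ we drop all interactions involving the first $k$ particles, and bound the semigroup of the others by its norm. Since $E_N(0)-E_{N-k}(0)\le k\mu$, we get the upper bound
\[
e^{2\tau\mu k}\int\Phi_k(\omega(-\tau))\,\Phi_k(\omega(\tau))\prod_{j\le k}G(\omega_j)W(d\omega_j)
\le e^{2\tau\mu k}\int\Phi_k^2\prod_{j\le k}\bar G(x_j)\,dx_j .
\]
Here $\Phi_k^2$ is the $k$-particle marginal of $\Phi^2$, and we used $2st\le s^2+t^2$ and the invariance of $G$ under time reversal. By the Gaussian tail of Brownian motion, $e^{2\tau\mu}\bar G\le\lambda f_S$ with $\lambda=\lambda(\tau)\to0$ as $\tau\to0$. Summing over all sets of labels yields $\PP[e^X]\le\langle\Phi,e^{\lambda\nu(f_S)}\Phi\rangle$. We fix $\tau$ so small that $C\lambda\le c_1/8$ in (\ref{herbst}). Markov's inequality then proves (\ref{few}).

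\medskip
\emph{Step 2: Splitting the Wiener measure.} For a path $\omega$ let $\bar x$ be the mean of its two endpoints. Its \emph{frame} is the path
\[
\theta(t)=\omega(t)-(1-|t|/\tau)(\omega(0)-\bar x),
\]
which has the same endpoints. Under the unrestricted Wiener measure, $\omega(0)-\bar x$ is a Gaussian vector independent of $\theta$. Let $\Theta$ be the distribution of $\theta$. Given its endpoints, $\theta$ consists of two Brownian bridges that meet at $\bar x$.

For each edge $e$ of the network choose one endpoint $a$ as its \emph{owner}, and call the other $b$. Consider the frames with $\bar x\in B_a$ and $\sup_t|\theta(t)-\bar x|\le1/8$. For such a frame and for $z\in B_a\cup B_b$, define a path $P_e(\theta,z)=\theta+\zeta$ as follows. The point $\bar x+\zeta(t)$ moves at constant speed from $\bar x$ to $z$ during $[-\tau,0]$, and returns during $[0,\tau]$. It follows the straight segment if $z\in B_a$. If $z\in B_b$ it goes straight to $x_a$, along the channel to $x_b$, and straight to $z$. The path $P_e(\theta,z)$ lies in $\Lambda\cap B(x_a,R_1)$, has midpoint $z$, and has the same endpoints as $\theta$.

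Let $W_e$ be the image of $\Theta(d\theta)\,dz$ under $P_e$. Then $W_e\ge cW$ on the paths at home at $a$, since these are of the form $P_e(\theta,z)$ with $z\in B_a$. Moreover, $W_e\le CW$. Indeed, the Gaussian density is bounded below at the displacements $\zeta(0)$ that occur. The frame of $P_e(\theta,z)$ is $\theta+\psi$, where $\psi=\zeta-(1-|t|/\tau)\zeta(0)$ vanishes at $0$ and $\pm\tau$. The Cameron--Martin density of this shift is $\exp(\int\dot\psi\cdot d\theta+\frac12\int|\dot\psi|^2)$. It is bounded, because $\dot\psi$ is a bounded step function with a bounded number of steps and $\theta$ has bounded oscillation.

A given path is charged by at most six of the measures $W_e$, because its endpoints determine the owner. For a small constant $\kappa>0$ we can therefore write
\[
W=\kappa\sum_eW_e+W',\qquad W'\ge0 .
\]
Insert this for every particle in $\PP$, and record which term is taken. A label is \emph{passive} if it takes $W'$. It is \emph{active on $e$} if it takes $\kappa W_e$, and it then has coordinates $(\theta_j,z_j)$. Given the paths, these choices are independent. A path at home at $a$ is active on any specified edge owned by $a$ with probability at least $c$.

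\medskip
\emph{Step 3: Splitting the interaction.} Condition on the passive paths and on the edges and frames of the active labels. This fixes all endpoints, and hence the factors $\Phi$ in $\PP$. With respect to Lebesgue measure, the midpoints of the active labels then have a density proportional to
\[
\prod_jG_j(z_j)\prod_{i<j}G_{ij}(z_i,z_j).
\]
Here $G_j$ is the Boltzmann factor between $j$ and the passive paths, and $G_{ij}$ is the one between $i$ and $j$. Each factor $G$ satisfies $\underline G\le G\le1$, with a lower bound $\underline G$ that does not depend on the active midpoints. Explicitly, let $\beta=2\tau\eps\|v\|_\infty$. We take $\underline G_j=e^{-\beta Y'_a}$, where $a$ owns the edge of $j$ and $Y'_a$ is the contribution of the passive paths to $Y_a$. We take $\underline G_{ij}=e^{-\beta}$ if the centers of the two owners' cavities are within distance $3R_1$. Otherwise $G_{ij}=\underline G_{ij}=1$.

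Write each factor as $\underline G+(G-\underline G)$, and call it \emph{marked} if the second term is taken. Given everything else, the factors are marked independently, with probabilities $1-\underline G/G$. An active label is \emph{isolated} if it occurs in no marked factor. Given the marks, the density does not depend on the midpoints of the isolated labels. These midpoints are therefore independent and uniform.

Call an open site \emph{deficient} if one of the edges it owns has fewer than $m$ isolated labels. On each edge between good sites, declare the $m$ smallest isolated labels to be free. Let $\GG$ be generated by the data on which we have conditioned, the marks, and the midpoints of the labels that are not free. Then (b) and (c) hold.

\medskip
\emph{Step 4: Counting.} Condition on the paths. Suppose that $a$ has at least $c_1/4\eps$ paths at home and that $Y_a\le C_1/\eps$, and let $e$ be owned by $a$. By Chebyshev's inequality, between $c/\eps$ and $C_1/\eps$ labels are active on $e$, except with probability $C\eps$. Given the active labels, each of those on $e$ is isolated with probability at least $e^{-\beta Y_a}\ge c$. Two labels have only one factor in common, and it is marked with probability at most $\beta$. The covariance of their being isolated is therefore at most $C\eps$, and the number of isolated labels on $e$ has variance at most $C/\eps$. If the constant in $m=\lfloor c/\eps\rfloor$ is small enough, it follows that $a$ is deficient with conditional probability at most $C\eps$. Given the paths, deficiency at sites more than a bounded distance apart is independent.

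Thus a site can be deficient for three reasons: it has too few paths at home, $Y_a$ is too large, or the conditional event just estimated occurs. If all sites of $S$ are deficient, at least $|S|/3$ of them share the same reason. Together with (\ref{few}) and (\ref{many}), this bounds the probability in (a) by $Ce^{C\Delta}2^{|S|}(C\eps)^{c|S|}$. This proves (a) for nonempty $S$, and for empty $S$ there is nothing to prove.
\end{proof}

Sites that are not good will be called \emph{bad}. Let $\sigma_x=0$ if the site $x$ is open and $\sigma_x=1$ otherwise. Let $F$ be a polynomial in variables $y_x$, indexed by sites, that is affine in each variable and has nonnegative coefficients. Part (a) of the proposition implies
\begin{equation}\label{poly}
\PP\big[F(\one_{\rm bad})\big]\le e^{C\Delta}F(\sigma+\delta),
\end{equation}
where $\sigma+\delta$ stands for $y_x=\sigma_x+\delta$.

\section{Routes}\label{S3}

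A \emph{route} is a random self-avoiding nearest-neighbor path or cycle $\pi$ of good sites, whose law depends on $\GG$. Its \emph{overlap} is the $\GG$-measurable number
\[
Q=\EE_{\pi,\pi'}\,e^{|\pi\cap\pi'|/m},
\]
where $\pi$ and $\pi'$ are independent samples and $|\pi\cap\pi'|$ counts their common sites. For a set $\TT$ of sites, consider the free labels on the edges inside $\TT$. Let $Z_\TT$ be the unordered set of their midpoints, and let $\WW_\TT$ be the sum of $L^{-1}e_1\cdot(\omega_j(0)-\omega_j(-\tau))$ over these labels. Put
\[
\vartheta_\TT=\EE\Big[\,\big|\EE[e^{i\phi\WW_\TT}\mid\GG,Z_\TT]\big|\ \Big|\ \GG\Big].
\]

\begin{lemma}[Shifting along a route]\label{L2}\
\begin{itemize}
\item[\rm(a)] Let $\phi=0$ and $a\ne b$. Suppose that with $\PP$-probability at least $\frac12$ there is a route from $a$ to $b$ with $Q\le Q_0$. Then
\[
\iint_{B_a\times B_b}\gamma(x,y)\,dx\,dy\ge\frac{m|B|}{8Q_0}.
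\]
\item[\rm(b)] If $\TT$ contains a route with overlap $Q$ that consists of cycles winding once in the direction $e_1$, then $\vartheta_\TT\le1-|1-e^{i\phi}|^2/8Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition on $\GG$. Sample $\pi=(a_0,\dots,a_n)$, and choose a free label $j_t$ uniformly on its $t$th edge. Choose independent uniform points $w_t\in B_{a_t}$, with $w_n=w_0$ if $\pi$ is a cycle. Define two configurations by
\[
z^-_{j_t}=w_{t-1},\qquad z^+_{j_t}=w_t\qquad(t=1,\dots,n).
\]
All other free midpoints are the same in both, and are independent and uniform.

Give a free label on the $t$th edge the sign $+1$ if its midpoint is in $B_{a_t}$, and $-1$ otherwise. Let $\xi_t$ be the mean of these $m$ signs. With respect to the conditional law of the free midpoints, $z^\pm$ has the density $\EE_\pi\prod_t(1\pm\xi_t)$. Different edges are independent, $\EE\xi_t=0$ and $\EE\xi_t^2=1/m$. Hence both densities have second moment at most
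\begin{equation}\label{second}
\EE_{\pi,\pi'}(1+1/m)^{|\pi\cap\pi'|}\le Q .
\end{equation}

(a) The midpoint sets of $z^-$ and $z^+$ are $X\cup\{x\}$ and $X\cup\{y\}$, with the same $X$ and with $x=w_0$, $y=w_n$. Let $dX$ be Lebesgue measure on unordered sets, and let $\Pi=N!\,\Psi^2$. Then
\[
\gamma(x,y)=\int\sqrt{\Pi(X\cup\{x\})\,\Pi(X\cup\{y\})}\,dX .
\]
Integrate the law of $(X,x,y)$ over the event that a route with $Q\le Q_0$ exists. The resulting measure has mass at least $\frac12$ and is supported in $\{x\in B_a,\,y\in B_b\}$. Call its density $q(X,x,y)$.

Given $\GG$, consider the triple $(z^-,j_1,y)$. As reference measure take the conditional law of the free midpoints, times counting measure on labels $j$, times $dy$. The density of the triple is
\[
\frac2{m|B|}\,\one(z_j\in B_a)\,\one(y\in B_b)\;\EE_\pi\Big[\one(j\text{ is on the first edge})\prod_{t\ge2}(1-\xi_t)\Big].
\]
A self-avoiding path from $a$ uses an edge at $a$ only in its first step. So, as in (\ref{second}), the square of this density integrates to at most $2Q/m|B|$. After integration over $\GG$, the reference measure projects to $\Pi(X\cup\{x\})\,dX\,dx\,dy$. Jensen's inequality gives
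\[
\int\frac{q^2}{\Pi(X\cup\{x\})}\le\frac{2Q_0}{m|B|}.
\]
The same bound with $\Pi(X\cup\{y\})$ follows from the triple $(z^+,j_n,x)$. Applying the Cauchy--Schwarz inequality twice, we find
\[
\frac14\le\Big(\int q\Big)^2\le\iint_{B_a\times B_b}\gamma\ \cdot\int\frac{q^2}{\sqrt{\Pi(X\cup\{x\})\Pi(X\cup\{y\})}}
\le\frac{2Q_0}{m|B|}\iint_{B_a\times B_b}\gamma .
\]

(b) Now $z^+$ and $z^-$ have the same set $Z_\TT$, while their values of $\WW_\TT$ differ by exactly one. Choose a function $h$ of $Z_\TT$ with $|h|=1$ and $\vartheta_\TT=\EE[he^{i\phi\WW_\TT}\mid\GG]$. Then $u=|1-he^{i\phi\WW_\TT}|$ satisfies $\EE[u^2\mid\GG]=2(1-\vartheta_\TT)$, and $|1-e^{i\phi}|\le u(z^+)+u(z^-)$. Taking expectations and using (\ref{second}), we get $|1-e^{i\phi}|\le2\sqrt{2Q(1-\vartheta_\TT)}$.
\end{proof}

We construct routes near a given curve. In the rest of this section lengths are measured in units of $M$. A \emph{spine} is a polygonal line $g(t)$, $0\le t\le T$, parametrized by arclength and running from a site $a$ to a site $b$, together with a width $d(t)$. There are two kinds.
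\begin{itemize}
\item An \emph{open} spine has $a\ne b$, length $T\le k_0\LL$, segments of length at most $\LL$, and
\[
d(t)=10+\min\{t,T-t\}^{2/3}.
\]
We require that each ball of radius $s\ge1$ meet the $d(t)$-neighborhoods of at most $k_0\log(2+s)$ segments. Here $k_0$ is a fixed constant.
\item A \emph{closed} spine is $g(t)=a+te_1$ with $T=\LL$, and
\[
d(t)=\min\big\{10+\min\{t,T-t\}^{2/3},\,w\big\},\qquad w=(C_0\LL/m)^{1/2},
\]
where $C_0$ is a large absolute constant.
\end{itemize}
The \emph{tube} $\TT$ of a spine is the set of sites within distance $3d(t)$ of some $g(t)$.

\begin{lemma}[Existence of routes]\label{L3}
There is an absolute constant $\delta_0>0$ such that the following holds if $m\ge m_0(k_0)$ and $\LL$ is large, depending on $k_0$ and $m$. For every spine there is a polynomial $F$ in the variables $y_x$, $x\in\TT$, affine in each variable and with nonnegative coefficients, with these properties.
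\begin{itemize}
\item[\rm(a)] If $F(\one_{\rm bad})<1$, there is a route in $\TT$ with $Q\le e^8$. It runs from $a$ to $b$ if the spine is open, and winds once in the direction $e_1$ if the spine is closed.
\item[\rm(b)] $F(\delta_0)\le e^{-6}$, where $F(\delta_0)$ is the value at $y_x\equiv\delta_0$.
\item[\rm(c)] For straight open spines, the monomials that contain a site at distance greater than $s$ from both $a$ and $b$ contribute $o(1)$ to $F(\delta_0)$ as $s\to\infty$, uniformly in $\LL$, $a$ and $b$.
\end{itemize}
\end{lemma}

\begin{proof}
Only bad sites in $\TT$ will be considered. A set is \emph{$k$-connected} if it is connected by steps of maximum norm at most $k$. The number of $2$-connected sets of size $s$ that contain a given site is at most $C^s$. We write $y^\Sigma=\prod_{x\in\Sigma}y_x$. A \emph{cluster} is a maximal $1$-connected set of bad sites.

Call a $1$-connected set $\Sigma\subset\TT$ an \emph{obstruction} if $\dist(\Sigma,\{a,b\})\le10|\Sigma|$, or if $\dist(\Sigma,g(t))\le d(t)\le|\Sigma|$ for some integer $t$. Let $O(y)=\sum y^\Sigma$, the sum being over all obstructions. For small $\delta_0$,
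\begin{equation}\label{obs}
O(\delta_0)\le C\sum_{s\ge1}s^3(C\delta_0)^s+C\sum_td(t)^3(C\delta_0)^{d(t)}\le C\delta_0+o(1)
\end{equation}
as $\LL\to\infty$. The term $o(1)$ comes from the times with $d(t)=w$ on a closed spine.

Let $U=g+S$ be the random curve of Lemma~\ref{L4} in the appendix. Round $U(t)$ to the nearest site at integer times and at $T$, and join successive sites by shortest lattice paths. This gives a lattice walk $u$ from $a$ to $b$, the \emph{guide}. Each of its sites lies within distance $5$ of $U(t)$, and hence within distance $d(t)$ of $g(t)$, for some integer $t$.

Suppose that no obstruction consists of bad sites. A cluster $\Sigma$ that meets the guide at time $t$ then has $|\Sigma|<d(t)$. It lifts to a finite subset of $\Z^3$ that does not enclose $a$ or $b$. Let $\partial\Sigma$ be the set of sites outside $\Sigma$, at distance one from it in the maximum norm, that can be joined to infinity by a nearest-neighbor path avoiding $\Sigma$. This set is nearest-neighbor connected, by Kesten's boundary theorem \cite[Theorem~4]{Tim}. It lies in $\TT$, so by maximality of $\Sigma$ its sites are good.

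The sites just before the first visit of $u$ to $\Sigma$ and just after the last one belong to $\partial\Sigma$. We replace the part of $u$ between them by a path in $\partial\Sigma$. Repeating this for the remaining clusters and erasing loops, we obtain a route
\[
\pi\subset u\cup\bigcup_{\Sigma\cap u\ne\emptyset}\partial\Sigma .
\]

For a closed spine we do this in the lift, from $a$ to $a+\LL e_1$. Since $S$ has Lipschitz constant $1/10$ and vanishes at both ends, the guide lies strictly between the planes through these two points orthogonal to $e_1$, apart from its endpoints. A site of the guide at distance $s$ from the nearer plane is within distance $2s$ of an endpoint. A cluster containing that site thus has $|\Sigma|<s/5$, so $\partial\Sigma$ also lies strictly between the planes. The lifted path therefore projects to a self-avoiding cycle that winds once.

Let $u'$ and $\pi'$ be an independent copy. A common site of $\pi$ and $\pi'$ either lies in $u\cap u'$, or is within distance one (in the maximum norm) of a $2$-connected component of the bad set that comes within distance one of both guides. Put $\zeta_\Sigma=e^{27|\Sigma|/m}-1$. It follows that $Q\le\bar Q(\one_{\rm bad})$, where
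\[
\bar Q(y)=\EE_{u,u'}\Big[e^{|u\cap u'|/m}\sum_{\{\Sigma_i\}}\prod_i\zeta_{\Sigma_i}y^{\Sigma_i}\Big].
\]
The sum is over all families, including the empty one, of disjoint $2$-connected subsets of $\TT$ that come within distance one of both guides. We define
\[
F=O+e^{-8}\bar Q .
\]
Then (a) holds.

Let $f_t=e^{-\dist(U(t),U')}$ for integer $t$, where $U'$ denotes the whole second curve. A set $\Sigma$ that comes close both to $U(t)$ and to $U'$ has at least $c\dist(U(t),U')-C$ sites. Since $\zeta_\Sigma\le27|\Sigma|e^{27|\Sigma|}/m$, we obtain for small $\delta_0$
\[
\frac{|u\cap u'|}m+\sum_\Sigma\zeta_\Sigma\,\delta_0^{|\Sigma|}\le I:=\frac Cm\sum_tf_t,
\qquad\text{and hence}\qquad\bar Q(\delta_0)\le\EE e^I .
\]
By Lemma~\ref{L4}, $\EE e^{4I}\le2$ if $m_0$ and $C_0$ are large. With (\ref{obs}) this proves (b).

For (c), the contribution to $O$ is a tail of the convergent sums in (\ref{obs}). The contribution to $\bar Q$ is at most $\EE[I_se^I]$, where $I_s\le I$ is the part of $\sum_\Sigma\zeta_\Sigma\delta_0^{|\Sigma|}$ that comes from sets containing a site at distance greater than $s$ from $a$ and $b$. Such a set either has at least $cs$ sites, or comes close to $U(t)$ only at times with $\min\{t,T-t\}\ge s/4$. By (\ref{mean}), $\EE I_s\to0$ as $s\to\infty$. Finally, $\EE[I_se^I]^2\le\EE[I_s]\,\EE[Ie^{2I}]\le C\,\EE I_s$.
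\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S4}

In both cases Lemma~\ref{L1} gives $N\le CL^3/\eps$. We shall prove that $N_0\ge cL^3/\eps$. Since $N_0\le N$, this implies both $N_0\ge cN$ and $N\ge cL^3/\eps$. We take $\eps$ so small that $\delta\le\delta_0/2$ and $m\ge m_0$.

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $M_0=6D$. Let $x_a$ be the center of the cell $a$, and call $a$ open if $B(x_a,2M)\subset\Lambda$. With straight channels this is a network.

Call a site \emph{central} if $x_a$ lies in the cube of side $\ell_0/2$ concentric with a room of level $0$. The rooms of level $0$ fill the fraction
\[
\Big(\frac{\ell_J}L\Big)^3\prod_{j<J}\Big(\frac{2\ell_j}{\ell_{j+1}}\Big)^3\ge1-C\sum_j\frac{r_j}{\ell_j}\ge1-C\ell_0^{-1/4}
\]
of the volume. For large $\ell_0$ there are therefore at least $c\LL^3$ central sites.

From a central site we construct a polygonal line to the door of the largest room. It first goes to the center of its room of level $0$, and from there to the center of the door. It then continues by one \emph{passage} for each level $j=0,\dots,J-1$. The passage of level $j$ starts at the center of the door of a room of level $j$ and advances by $r_j/2$ in the direction $e_1$. It then runs, orthogonally to $e_1$, to the axis of the enclosing room of level $j+1$. Finally it follows that axis to the door of that room.

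The passage of level $j$ has length at most $C\ell_j$. Since $r_j\le2r_{j-1}$ for large $\ell_0$, it keeps a distance at least $r_j/2$ from $\Gamma$. It lies in the room of level $j+1$ and does not enter the room of level $j$. Consequently, if $i\ge j+2$, the passages of levels $i$ and $j$ are at distance at least $r_{i-1}\ge r_i/2$.

Join two distinct central sites $a$ and $b$ by following the line from $a$ and then the line from $b$ backwards. On a passage of level $j$ we have $Md(t)\le C\ell_j^{2/3}$. This is much smaller than $r_j=\ell_j^{3/4}$ if $\ell_0$ is large, and the same holds inside the rooms of level $0$. All sites of the tube are therefore open. If a ball of radius $s$ meets the neighborhoods of two passages of the same line, of levels $j$ and $i\ge j+2$, then $r_i\le Cs$. So it meets the neighborhoods of at most $C\log(2+s)$ segments. We have thus constructed an open spine, with $k_0$ independent of $J$, $a$ and $b$.

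Take $\phi=0$, so that $\Delta=0$. By (\ref{poly}) and Lemma~\ref{L3}, there is a route from $a$ to $b$ with $Q\le e^8$, except with probability $e^{-6}$. Lemma~\ref{L2}(a) gives $\iint_{B_a\times B_b}\gamma\ge c/\eps$. Since $\gamma\ge0$, summing over the pairs of central sites yields $N_0\ge cL^3/\eps$.

We turn to (\ref{nosf}). The lower bound is the diamagnetic inequality. For the upper bound let $f$ be a real function that is locally Lipschitz on $\Lambda$, with bounded gradient. The trial state $e^{i\nu(f)}\Psi$ gives
\begin{equation}\label{trial}
E_N(A)-E_N(0)\le\frac12\int|A+\nabla f|^2\varrho ,
\end{equation}
where $\varrho$ is the density of $\Psi$. The choice $f=0$ settles the case $R^{8/9}<\ell_0$. Otherwise let $j$ be the largest level with $\ell_j\le R^{8/9}$.

Put $f=0$ outside the rooms of level $j$. In a room of level $j$ whose door has center $x_0$, put
\[
f(x)=-\chi\big(|x-x_0|/r_j\big)\,A(x_0)\cdot(x-x_0),
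\]
where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. This function vanishes near the door and jumps only across the wall, so it is admissible. We have $|A+\nabla f|\le C\alpha$ everywhere. Inside the rooms, at distance at least $2r_j$ from the center of the door, we have $|A+\nabla f|\le C\alpha\ell_j/R$. The remaining set, together with its unit neighborhood, has volume at most $CL^3\sum_{i\ge j}r_i/\ell_i\le CL^3\ell_j^{-1/4}$. By Lemma~\ref{L1}, the right side of (\ref{trial}) is at most
\[
\frac{CL^3}\eps\,\alpha^2\Big(\frac{\ell_j^2}{R^2}+\ell_j^{-1/4}\Big)\le CR^{-2/9}N\alpha^2 .
\]
The statement about the superfluid fraction is the case of constant $A$ and $R=L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We write $\mathbf P$ and $\mathbf E$ for probability and expectation with respect to the cubes. Call a site $a$ open if the following two conditions hold. First, its cell contains a ball $B(x_a,3D)$ that meets only vacant cubes, where $x_a$ is the center of a unit cube that is joined by a vacant path to distance $M/2$. Second, the concentric cube of side $5M$ contains only one vacant cluster of diameter at least $M/2$.

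The probability of the first condition tends to one as $M\to\infty$, by the Harris inequality and the ergodic theorem. For the second condition this is the standard consequence of the Grimmett--Marstrand theorem \cite{GM}, valid for all $p>p_c$; see \cite{PP} and \cite[Section~7.4]{Gri}. If $a$ and $b$ are neighboring open sites, then $x_a$ and $x_b$ lie in the same vacant cluster of the large cube around $a$. A path through the centers of vacant cubes provides a channel, with $\ell=(10M_0)^3$. This is a network in $\Lambda$ for every admissible $\Gamma$.

The variables $\sigma_x$ are independent beyond a bounded number of cells. We can therefore fix $M_0$ so large that $\mathbf E\prod_{x\in S}\sigma_x\le(\delta_0/2)^{|S|}$ for all $S$. For the polynomial of any spine, Lemma~\ref{L3}(b) then gives
\begin{equation}\label{ann}
\mathbf E\,F(\sigma+\delta)\le F(\delta_0)\le e^{-6}.
\end{equation}
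The events that we impose below involve only $\sigma$, so they do not depend on $\Gamma$.

\medskip
\emph{Condensation.} Take $\phi=0$. Consider all pairs of sites $a,b$ at distance between $\LL/10$ and $\LL/4$, with straight spines, and put $F_{ab}=F(\sigma+\delta)$. Split $F_{ab}$ into the monomials described in Lemma~\ref{L3}(c) and the rest. The first part has expectation $o(1)$ as $s\to\infty$. For fixed $s$, the second part is bounded and depends only on the cubes within a bounded distance of $a$ or $b$. Its average over the pairs thus has variance $O(\LL^{-3})$.

Let $\LL\to\infty$ and then $s\to\infty$. By (\ref{ann}), the average of $F_{ab}$ is at most $\frac14$ with $\mathbf P$-probability tending to one. On this event at least half of the pairs have $F_{ab}\le\frac12$. For these pairs, (\ref{poly}) and Lemmas~\ref{L3}(a) and~\ref{L2}(a) give $\iint_{B_a\times B_b}\gamma\ge c/\eps$. Summing over them, we get $N_0\ge cL^3/\eps$.

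\medskip
\emph{Superfluidity.} Let $\phi\ne0$. Choose $k$ closed spines at mutual distances at least $10w$, with
\[
k\ge c\,\LL^2/w^2\ge cL/\eps .
\]
Let $\TT_1,\dots,\TT_k$ be their tubes and $F_1,\dots,F_k$ their polynomials.

Write $\Psi_A=h\Phi$ with $h$ symmetric and $|h|=1$, and let $\WW=L^{-1}\sum_je_1\cdot(\omega_j(0)-\omega_j(-\tau))$. We express $e^{-\tau H_N(A)}\Psi_A=e^{-\tau E_N(A)}\Psi_A$ by the Feynman--Kac--It\^o formula, multiply by $\bar h\,e^{-\tau H_N(0)}\Phi$, and integrate. The result is
\[
e^{-\tau\Delta}\big\langle\Phi,e^{-\tau(H_N(0)-E_N(0))}\Phi\big\rangle
=\PP\big[e^{-i\phi\WW}\,h(\omega(-\tau))\,\bar h(\omega(0))\big].
\]
By Jensen's inequality and the diamagnetic inequality, the left side is at least $e^{-2\tau\Delta}$.

On the right side, condition on $\GG$, on the free midpoints that belong to no tube, and on the sets $Z_{\TT_i}$. This fixes both factors $h$, and it fixes $\WW-\sum_i\WW_{\TT_i}$. The tubes are conditionally independent, by Proposition~\ref{P1}(c). Hence
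\begin{equation}\label{prod}
e^{-2\tau\Delta}\le\PP\Big[\prod_{i=1}^k\vartheta_{\TT_i}\Big].
\end{equation}

Say that the $i$th tube \emph{fails} if $F_i(\one_{\rm bad})\ge1$. If it does not fail, then $\vartheta_{\TT_i}\le e^{-c\phi^2}$ by Lemmas~\ref{L3}(a) and~\ref{L2}(b). The tubes are disjoint, so (\ref{poly}) applies to products of the $F_i$. It shows that
\[
\PP(\text{at least $k/2$ tubes fail})\le e^{C\Delta}\,\Xi,\qquad
\Xi=\sum_{|I|=\lceil k/2\rceil}\ \prod_{i\in I}F_i(\sigma+\delta).
\]
For large $L$ the factors are independent under $\mathbf P$. Thus (\ref{ann}) gives $\mathbf E\,\Xi\le2^ke^{-3k}\le e^{-2k}$, and so $\Xi\le e^{-k}$ with $\mathbf P$-probability at least $1-e^{-k}$. On this event (\ref{prod}) becomes
\[
e^{-2\tau\Delta}\le e^{-c\phi^2k}+e^{C\Delta-k}.
\]
Either $C\Delta\ge k/2$, or the last term is at most $e^{-k/2}$. In both cases $\Delta\ge c\phi^2k$ for large $L$. Since $k\ge cL/\eps\ge cN/L^2$, this means that $f_s(\phi)\ge c$.
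\end{proof}

\section{Some open problems}\label{S5}

\noindent$\bullet$\enspace The walls in Theorem~\ref{T1} are imposed from outside. Does condensation imply superfluidity for a translation invariant Hamiltonian with a finite-range interaction, away from phase coexistence?

\smallskip
\noindent$\bullet$\enspace Theorem~\ref{T2} includes the case $\Gamma=\emptyset$, but it only gives $f_s\ge c$. We have not settled the problem, posed in \cite{LSYs}, of showing that a homogeneous Bose liquid has $f_s=1$ although its condensate is depleted.

\smallskip
\noindent$\bullet$\enspace The constant $c$ in Theorem~\ref{T2} is far from optimal. As $\eps\to0$ one expects $f_s$ to converge to an effective conductivity, with the Gross--Pitaevskii density as the local coefficient. It would be interesting to prove this, and to compare the rates at which $f_s$ and $N_0/N$ vanish as $p\downarrow p_c$.

\smallskip
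\noindent$\bullet$\enspace Our routes lie in a single time slice. Routes that also move in imaginary time should give condensation with much narrower passages. What is the smallest exponent in $r_j=\ell_j^{\,\theta}$ for which the ground state is condensed?

\smallskip
\noindent$\bullet$\enspace Step 3 of Proposition~\ref{P1} uses the boundedness of $v$. It would be desirable to have a version for hard spheres at low density, and one for positive temperature.

\section*{Appendix: Unpredictable guides}

The following construction is a variant of those in \cite{BPP,HaM}. Lengths are in units of $M$, and sums over $t$ run over the integers in $[0,T]$.

\begin{lemma}[Random curves with few encounters]\label{L4}
For every spine there is a random function $S:[0,T]\to\R^3$ with Lipschitz constant at most $1/10$, with $S(0)=S(T)=0$ and $|S(t)|\le d(t)/2$, that has the following properties. Let $U$ and $U'$ be independent copies of $g+S$, and let $f_t=e^{-\dist(U(t),U')}$. Then
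\[
\EE\exp\Big(\lambda\sum_tf_t\Big)\le2
\]
if $0\le\lambda\le c(k_0)$ for an open spine, and if $0\le\lambda(1+T/w^2)\le c$ for a closed one. For an open spine, moreover,
\begin{equation}\label{mean}
\EE f_t\le C\big(1+\min\{t,T-t\}\big)^{-5/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi_{j,i}$ be independent and uniform in $[0,1]^3$, and put
\[
S(t)=\kappa\sum_{j\ge0}\sum_i2^{2j/3}\,\xi_{j,i}\,\big(1-|2^{-j}t-i|\big)_+ .
\]
We keep only the terms whose support $[(i-1)2^j,(i+1)2^j]$ lies in $[0,T]$. For a closed spine we also require $2^{2j/3}\le w$. The terms with a given $j$ have a sum that is bounded by $C\kappa2^{2j/3}$, has Lipschitz constant $C\kappa2^{-j/3}$, and vanishes at $0$ and $T$. Summing over $j$, we obtain the deterministic bounds for a small absolute constant $\kappa$.

Let $0\le s<t$, and suppose that $h=\min\{t-s,T-t\}\ge4$. Take the largest permitted $j$ with $2^{j+1}\le h$, and let $i$ be the integer nearest to $2^{-j}t$. The corresponding tent function is supported in $(s,T)$ and is at least $\frac12$ at $t$. Given $U'$ and all coefficients other than $\xi_{j,i}$, the point $U(t)$ is therefore uniform in a cube. Its side $q$ is comparable to $h^{2/3}$ for an open spine, and to $\min\{h^{2/3},w\}$ for a closed one.

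On each segment of the spine, $U'$ advances in the direction of that segment with speed at least $9/10$. Hence $U'$ spends a time at most $C\rho\log(2+\rho)$ in any ball of radius $\rho\ge1$. For a closed spine the logarithm is absent. It follows that the integral of $e^{-\dist(\cdot,U')}$ over the cube is at most $Cq\log(2+q)$, or $Cq$ in the closed case. Thus
\[
\EE\big[f_t\ \big|\ U',\ U|_{[0,s]}\big]\le
\begin{cases}Ch^{-5/4}&\text{for an open spine,}\\ C\big(h^{-4/3}+w^{-2}\big)&\text{for a closed spine.}\end{cases}
\]
With $s=0$, and with the trivial bound $f_t\le1$ near the ends, this gives (\ref{mean}). It also shows that the conditional expectation of $\sum_{t>s}f_t$ is at most $K$, uniformly in $s$. Here $K=C$ for an open spine and $K=C(1+T/w^2)$ for a closed one, and we may assume that also $\EE\sum_tf_t\le K$.

For $\lambda\le1$ we have $e^{\lambda f_t}\le1+2\lambda f_t$. Expanding the product over $t$ and conditioning successively, starting from the last factor, we find
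\[
\EE\exp\Big(\lambda\sum_tf_t\Big)\le\sum_{n\ge0}(2\lambda K)^n\le2
\]
whenever $\lambda K\le\frac14$.
\end{proof}

\end{document}
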